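\documentclass[11pt,leqno]{amsart}
\usepackage{amsthm,amsfonts,amssymb,amsmath}
\numberwithin{equation}{section}

\newcommand\R{\mathbb R}
\newcommand\C{\mathbb C}
\newcommand\Z{\mathbb Z}
\renewcommand\d{\partial}
\newcommand\eps{\varepsilon}
\newcommand\cA{\mathcal A}
\newcommand\cD{\mathcal D}
\newcommand\cE{\mathcal E}
\newcommand\cF{\mathcal F}
\newcommand\cH{\mathcal H}
\newcommand\cK{\mathcal K}
\newcommand\cL{\mathcal L}
\newcommand\cP{\mathcal P}
\newcommand\cR{\mathcal R}
\newcommand\cS{\mathcal S}
\newcommand\cT{\mathcal T}
\newcommand\cV{\mathcal V}
\newcommand\cX{\mathcal X}
\newcommand\cY{\mathcal Y}
\newcommand\nn{\mathfrak n}
\newcommand\Id{\mathrm{Id}}
\newcommand\diag{\operatorname{diag}}
\newcommand\ran{\operatorname{ran}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
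\newtheorem{remark}[theorem]{Remark}

\title[Nonlinear stability of inviscid roll waves]
{Nonlinear stability of periodic roll waves of the Richard--Gavrilyuk equations and general systems of hyperbolic balance laws}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that diffusive spectral stability implies nonlinear stability on the whole line, with heat-kernel decay rates, for discontinuous periodic traveling waves of $n\times n$ hyperbolic balance laws. At high frequencies we assume the condition under which Rodrigues and Zumbrun obtained linear damping estimates; for $n\le 6$ it is their high-frequency spectral stability condition. The theorem allows a small localized inhomogeneity in the source. Solutions then converge, modulo phase, to a time-periodic train of shocks that we construct. This answers the question of Rodrigues and Zumbrun on the passage from spectral to nonlinear stability for both Richard--Gavrilyuk models, including the $4\times4$ model, which is not strictly hyperbolic and has an undamped mode. The main tool is an estimate that slaves the whole solution, with no loss of derivatives, to finitely many low-frequency amplitudes.
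\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{s:intro}

This paper establishes the nonlinear stability of spectrally stable roll waves, that is, periodic trains of shocks, for systems of balance laws
\begin{equation}\label{blaw}
\d_t(f_0(W))+\d_x(f(W))=R(W,b(x)),\qquad W\in\R^n,\quad x\in\R .
\end{equation}
The function $b$ is a small, localized, possibly vector-valued inhomogeneity. The classical stability problem is the case $b\equiv0$.

Roll waves appear in inclined channels when uniform flow is unstable. Dressler \cite{Dr} constructed them for the Saint-Venant equations (SV). Richard and Gavrilyuk \cite{RG} brought the profiles into close agreement with experiment by adding two enstrophies to the model. Their full system (RG4) has four equations. Holding the bottom enstrophy constant gives a system (RG3) of three.

For smooth periodic waves of viscous systems, the passage from spectral to nonlinear stability is well understood \cite{JZN,JNRZ,RZ16}. For inviscid systems it is known for fronts with a single discontinuity \cite{YZ,FR,ABYZ}. An inviscid roll wave has infinitely many free boundaries and a sonic point in each period, and there is neither smoothing nor a spectral gap. Noble \cite{No} proved that roll waves of (SV) persist under perturbation for short times. Johnson, Noble, Rodrigues, Yang and Zumbrun \cite{JNRYZ} developed the spectral theory. In the scalar case, periodic waves are unstable \cite{DR}.

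The closest work to ours is that of Rodrigues and Zumbrun \cite{RZ}, who proved linear high-frequency damping estimates for general systems. They propose as the eventual goal a proof that spectral stability implies nonlinear stability for (SV), (RG3) or (RG4). They single out (RG3), and they observe that (RG4) is degenerate and lies outside even their linear analysis. Nonlinear damping for roll waves is still listed as a prospective application in \cite{Ba}.

We reach this goal for general diffusively stable waves (Theorem~\ref{main}), and deduce it for (RG3) and (RG4) (Corollary~\ref{RGcor}). When $b\equiv0$, a small integrable perturbation yields a global solution in which no shock is created or lost. Each shock stays near its unperturbed path, and the solution converges to a modulation of the wave at the rate $t^{-\frac12(1-\frac1q)}$ in $L^q$.

For (RG4) such convergence is impossible, because a perturbation of the bottom enstrophy is carried by the fluid and never decays. In mass coordinates it acts as an inhomogeneity $b$ through which the shocks keep passing. We show that \eqref{blaw} has a time-periodic solution that is asymptotic to the roll wave, with a phase shift, as $x\to\pm\infty$, and that this solution attracts nearby ones at the same rates. In the terminology of \cite{SS} it is a transmission defect. See \cite{GSU,BNSZ} for the stability of defects in parabolic equations.

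As in the viscous theory, spectral stability is a hypothesis. We verify it for an explicit system in Appendix~\ref{s:example}, but not for the Richard--Gavrilyuk models, whose spectrum is discussed in \cite[Section~5]{RZ}. The theorem does not cover (SV), for which $0$ is an eigenvalue at every Floquet exponent \cite{JNRYZ}.

\subsection{Reader's guide}
The proof has three ingredients.

{\bf Straightening the shocks in time.} We fix the shocks by deforming $t$ and leaving $x$ unchanged. Then $b$ remains a known function, and only derivatives of the phase enter the equations. The problem becomes a lattice of hyperbolic systems, one for each cell between consecutive shocks. If \eqref{blaw} contains $r$ conservation laws, the lattice has $r+1$.

{\bf Slaving to critical modes.} A damping estimate controls high derivatives by the $L^2$ norm. We improve this to control by the $r+1$ critical Bloch amplitudes alone, in every $\ell^q$ norm over the cells. The nonlinear damping estimate uses the weights of \cite{RZ}, which build on \cite{DR}. The improvement comes from a compactness--uniqueness argument of the kind used in control theory \cite{BLR}. We need neither Green function bounds nor high-frequency resolvent bounds.

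{\bf The inhomogeneity.} The critical amplitudes solve convection--diffusion equations with sources in divergence form, which we treat as in the theory of diffusion waves \cite{LZ}. The inhomogeneity contributes a linear term that does not decay in time. This term is harmless because the diffusion waves cross it at nonzero speed. The same transversality removes a small divisor in the construction of the time-periodic solution. There we avoid a loss of derivatives by first prescribing the critical amplitudes through a feedback term, a device reminiscent of \cite{FJKT}.

\subsection{Plan of the paper}
Section~\ref{s:general} gives the assumptions and the main theorem. Section~\ref{s:lattice} sets up the lattice system, and Section~\ref{s:spec} isolates its critical modes. Section~\ref{s:damp} proves the damping and slaving estimates, and Section~\ref{s:nonlin} proves the theorem. Section~\ref{s:RG} treats the Richard--Gavrilyuk equations, and Section~\ref{s:disc} lists open problems.

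\section{General systems}\label{s:general}

\subsection{Structural assumptions}
Let $f_0,f,R$ be smooth. Assume that the first $r$ components of $R$ vanish identically, where $0\le r<n$, and let $P$ be the projection on these components.

Let $\bar W(x-ct)$ be a periodic solution of \eqref{blaw} for $b\equiv0$, with one shock per period. We suppose $c\ne0$; see Remark~\ref{homrmk}. After rescaling, and reflecting $x$ if necessary, the speed and the period equal $1$ and $\bar W$ jumps at the integers. We write $\bar f_0=f_0(\bar W)$, $\bar f=f(\bar W)$, $\bar R=R(\bar W,0)$, and $[g]=g(0^+)-g(1^-)$. Thus $\bar f'-\bar f_0'=\bar R$ on $(0,1)$ and $[\bar f]=[\bar f_0]$. Set
\[
A=(df\,df_0^{-1})(\bar W)-\Id,\qquad E=d_WR(\bar W,0)\,df_0(\bar W)^{-1}.
\]
We make the structural assumptions of \cite[Section~4]{RZ}.
\begin{itemize}
\item[(H1)] $\bar W$ is smooth on $[0,1]$, $df_0(\bar W)$ is invertible, and $A$ has real simple eigenvalues $\alpha_1,\dots,\alpha_n$. For $i<n$, $\alpha_i$ does not vanish. The last one, $\alpha_n$, vanishes only at a point $y_*\in(0,1)$, and $\alpha_n'(y_*)>0$.
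\end{itemize}
Let $T=(T_1,\dots,T_n)$ be a smooth matrix of eigenvectors, let $\alpha=T^{-1}AT$, and let $\gamma=\diag(\gamma_i)$ be the diagonal part of $T^{-1}((AT)'-ET)$. For $i<n$, the $i$th characteristic enters the cell at $y_i^{\rm in}\in\{0,1\}$ and leaves it at $y_i^{\rm out}=1-y_i^{\rm in}$. Thus $y_i^{\rm in}=0$ when $\alpha_i>0$.
\begin{itemize}
\item[(H2)] (Lopatinsky condition) The vectors $(AT_i)(y_i^{\rm in})$, $i<n$, and $[\bar f_0]$ form a basis of $\R^n$.
\end{itemize}
Given numbers $Z_i(0),Z_i(1)$, put $Z^{\rm in}=(Z_i(y_i^{\rm in}))_{i<n}$ and $Z^{\rm out}=(Z_i(y_i^{\rm out}))_{i<n}$. By (H2) there is a matrix $\mathsf C$ such that
\begin{equation}\label{refl}
\sum_{i<n}\big((AT_iZ_i)(0)-(AT_iZ_i)(1)\big)\in\R[\bar f_0]
\quad\Longleftrightarrow\quad Z^{\rm in}=\mathsf CZ^{\rm out}.
\end{equation}
Set $B=\diag\big(e^{-\int_0^1\gamma_i/|\alpha_i|}\big)_{i<n}\,\mathsf C$. Up to conjugation by a diagonal matrix of signs, this is the matrix $B$ of \cite{RZ}.

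\subsection{Spectral conditions}
The high-frequency condition is
\begin{itemize}
\item[(D0)] $\|SBS^{-1}\|<1$ for some positive diagonal matrix $S$.
\end{itemize}
When $n\le6$, it is equivalent to the high-frequency spectral stability condition of \cite[Section~4.1]{RZ}, namely that $UB$ has spectral radius less than $1$ for all diagonal unitary $U$. See \cite[Lemma~2.1]{RZ}, and also \cite{CBA}, where both conditions arise in boundary control.

Fix an integer $k\ge1$ such that
\begin{equation}\label{kreg}
\vartheta_k:=(k-\tfrac12)\alpha_n'(y_*)+\gamma_n(y_*)>0,
\end{equation}
and let $\cD=\{w\in H^k(0,1):Aw'\in H^k(0,1)\}$. The eigenvalue problem of \cite{JNRYZ,RZ} at Floquet exponent $\xi\in[-\pi,\pi]$ is given by the pencil $\cT_0(\lambda,\xi):\cD\times\C\to H^k\times\C^n$,
\[
\cT_0(\lambda,\xi)(w,\eta)=
\begin{pmatrix}\lambda w+(Aw)'-Ew\\
\eta\,(\lambda[\bar f_0]-[\bar R])+(Aw)(0)-e^{-i\xi}(Aw)(1)\end{pmatrix}.
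\]
Here $w$ is the perturbation of $f_0(W)$ and $\eta$ is the shift of the shock. The pencil is Fredholm of index zero for $\Re\lambda>-\vartheta_k$ (Lemma~\ref{fred}). We assume diffusive spectral stability in its usual form \cite{JNRZ}.
\begin{itemize}
\item[(D1)] $\cT_0(\lambda,\xi)$ is injective whenever $\Re\lambda\ge0$ and $(\lambda,\xi)\ne(0,0)$.
\item[(D2)] At $\xi=0$ the eigenvalue $0$ has algebraic multiplicity $r+1$. It splits into
\[
\lambda_l(\xi)=-ic_l\xi-\nu_l\xi^2+O(\xi^3),\qquad l=0,\dots,r,
\]
with the $c_l$ real and distinct and $\nu_l>0$.
\end{itemize}
Finally, we ask that no group velocity vanish in the frame where $b$ is at rest.
\begin{itemize}
\item[(N)] $1+c_l\neq0$ for $l=0,\dots,r$.
\end{itemize}

\subsection{Main result}
For a function $g$ on $\R\setminus\Z$, let $\|g\|_{p,q}$ be the $\ell^q(\Z)$ norm of the sequence $\|g\|_{H^p(j,j+1)}$. For $p\ge1$ it controls $\|g\|_{L^q(\R)}$. We describe a solution $W$ by a shape $V$, which jumps only at $\zeta\in\Z$, and a phase $\psi$:
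\begin{equation}\label{straight}
V(\zeta,\tau)=W\big(\zeta+\tau,\ \tau+\psi(\zeta,\tau)\big).
\end{equation}
The roll wave corresponds to $V=\bar W$, $\psi=0$.

We consider $b\in C^\infty$ and initial data $W_0$ that jump at points $x_j$, $j\in\Z$, are $C^\infty$ on each $[x_j,x_{j+1}]$, and satisfy the compatibility conditions of all orders for a single shock to issue from each $x_j$. Their size is measured by
\[
\cE_0=\|b\|_{s,1}+|x_0|+\sum_{j\in\Z}\Big(|x_{j+1}-x_j-1|
+\big\|W_0(x_j+(x_{j+1}-x_j)\,\cdot)-\bar W\big\|_{H^s(0,1)}\Big).
\]
The displacement $x_j-j$ may have different limits at $\pm\infty$.

\begin{theorem}\label{main}
Assume {\rm(H1)--(H2)}, {\rm(D0)--(D2)} and {\rm(N)}, and let $s\ge k+2$ be an integer. There are $\eps_0,C>0$ with the following properties.
\begin{enumerate}
\item If $\|b\|_{s,1}\le\eps_0$, then \eqref{blaw} has a piecewise $C^1$ solution $W^b$ that is $1$-periodic in $t$, whose shape and phase satisfy
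\[
\|\psi^b\|_{L^\infty}+\sup_{\tau\in\R}\|(V^b-\bar W,\nabla\psi^b)(\cdot,\tau)\|_{s,1}\le C\|b\|_{s,1}.
\]
\item If $\cE_0\le\eps_0$, then the piecewise smooth solution with data $W_0$ exists for all $t\ge0$. Its only singularities are the Lax shocks issuing from the $x_j$. For $\tau\ge1$ it has the form \eqref{straight}, with
\[
\|\psi(\cdot,\tau)\|_{L^\infty}+\|(V-\bar W,\nabla\psi)(\cdot,\tau)\|_{s,1}\le C\cE_0
\]
and, for $1\le q\le\infty$,
\begin{equation}\label{decay}
\|(V-V^b,\nabla\psi-\nabla\psi^b)(\cdot,\tau)\|_{s-1,q}\le C\cE_0\,\tau^{-\frac12(1-\frac1q)} .
\end{equation}
\end{enumerate}
\end{theorem}

\begin{remark}\label{homrmk}
When $b\equiv0$ we have $V^b=\bar W$ and $\psi^b=0$. In this case $c\ne0$ and {\rm(N)} are no restriction, since both hold in a suitable moving frame and the other hypotheses do not depend on the frame. Viewing the phase as a function $\tilde\psi$ of $(x,t)$, we obtain in particular
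\[
|W(x,t)-\bar W(x-t+\tilde\psi(x,t))|+|\nabla\tilde\psi(x,t)|\le C\cE_0\,t^{-1/2},\qquad t\ge2 .
\]
\end{remark}

Below, constants implicit in $\lesssim$ depend only on the system, the wave, $k$ and $s$.

\section{A lattice formulation}\label{s:lattice}

\subsection{The equations}
Pulling back the form $f_0\,dx-f\,dt$ by the map in \eqref{straight} turns \eqref{blaw} into
\begin{equation}\label{pulled}
\d_\tau\big(f_0(V)-\psi_\zeta f(V)\big)+\d_\zeta\big((1+\psi_\tau)f(V)-f_0(V)\big)
=(1+\psi_\tau-\psi_\zeta)R(V,b(\zeta+\tau)).
\end{equation}
Fix a smooth $\rho$ that equals $0$ on $[0,\frac13]$ and $1$ on $[\frac23,1]$. On the cell $\zeta=j+y$, $0\le y\le1$, we take $\psi=(1-\rho(y))\psi_j(\tau)+\rho(y)\psi_{j+1}(\tau)$. With $\kappa_j=\psi_{j+1}-\psi_j$ and $\sigma_j=\psi_j'$,
\begin{equation}\label{dpsi}
\psi_\zeta=\rho'\kappa_j,\qquad \psi_\tau=(1-\rho)\sigma_j+\rho\sigma_{j+1}.
\end{equation}
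The unknown on this cell is $u_j=(v_j,\kappa_j)$, where
\[
v_j=f_0(V)-\psi_\zeta f(V)-\bar f_0 .
\]
For small $u_j$, $V$ is a smooth function of $(y,v_j,\kappa_j)$. Put $b_j(y,\tau)=b(j+y+\tau)$ and
\[
\cF_j=(1+\psi_\tau)f(V)-f_0(V)-(\bar f-\bar f_0),\qquad
\cR_j=(1+\psi_\tau-\psi_\zeta)R(V,b_j)-\bar R .
\]
Through \eqref{dpsi}, we regard these as smooth functions of $(y,v_j,\kappa_j,\sigma_j,\sigma_{j+1},b_j)$. Then \eqref{pulled}, with its Rankine--Hugoniot conditions, is the case $F=0$ of
\begin{equation}\label{lat}
\d_\tau v_j+\d_y\cF_j=\cR_j+F_j^v,\qquad
\kappa_j'=\sigma_{j+1}-\sigma_j+F_j^\kappa,\qquad
\cF_j|_{y=0}=\cF_{j-1}|_{y=1}.
\end{equation}
The forcing $F_j=(F^v_j,F^\kappa_j)$ is needed only in Section~\ref{s:defect}. It takes values in a fixed finite-dimensional subspace $\cV$ of $C_c^\infty((\frac13,\frac23);\R^n)\times\R$.

We write $|u_j|_p^2=\|v_j\|^2_{H^p(0,1)}+\kappa_j^2$, and $\|u\|_{p,q}$ for the $\ell^q$ norm of $|u_j|_p$. The same notation is used for other sequences of functions and numbers.

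The linearization of the last equation in \eqref{lat} is
\[
(Av_j)(0)-(Av_{j-1})(1)+\sigma_j[\bar f_0]=0 .
\]
Since $[\bar f_0]\ne0$, that equation can be rewritten near zero as
\begin{equation}\label{RH}
\sigma_j=\Sigma\big(v_j(0),v_{j-1}(1)\big),\qquad \mathcal B\big(v_j(0),v_{j-1}(1)\big)=0 .
\end{equation}
Here $\Sigma$ and $\mathcal B$ are smooth and vanish at zero, and the linear part of $\mathcal B$ is $(Av_j)(0)-(Av_{j-1})(1)$ modulo $[\bar f_0]$. In particular $\sigma$ is a function of $u$.

The first equation in \eqref{lat} has the quasilinear form
\begin{equation}\label{quasi}
\d_\tau v_j+\cA\,\d_yv_j=\cH+F_j^v ,
\end{equation}
with $\cA=A$, $\cH=0$ and $\d_v\cH=E-A'$ at the zero state. Within distance $\frac13$ of the $j$th shock, it involves neither $\kappa$, nor $F$, nor $\sigma_i$ for $i\ne j$. By induction on $m$, we therefore have on each side of this shock
\begin{equation}\label{jets}
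\d_\tau^mv=(-\cA)^m\d_y^mv+h_m .
\end{equation}
Here $h_m$ is a smooth function, vanishing at zero, of the $y$-derivatives of order less than $m$ of $v$ on both sides of the shock and of $b(j+\tau),\dots,b^{(m-1)}(j+\tau)$.

\subsection{Local theory}
We use the classical local theory for smooth solutions and for a single Lax shock satisfying (H2) \cite{LY,Me}. Piecewise smooth compatible data that are $H^s$-close to a given solution, $s\ge3$, generate a unique piecewise smooth solution for a uniform time. It has finite speed of propagation. It also obeys the usual $H^s$ energy estimates, which control traces on the shock and on spacelike curves.

\begin{lemma}\label{local}
\begin{enumerate}
\item Let $F=g+\mathsf Mu$, where $g$ is continuous in $\tau$ with values in $\ell^1(\cV)$ and $\mathsf M:\ell^1(H^k\times\R)\to\ell^1(\cV)$ is a fixed bounded operator. Let $u(0)$ be smooth and compatible, with $\eps:=\|u(0)\|_{s,1}+\|b\|_{s,1}+\sup_\tau\|g\|_{s,1}$ small. Then \eqref{lat} has a unique solution on a fixed interval $[0,\tau_*]$. It is smooth in $y$, remains compatible, and is continuous and $O(\eps)$ in the norm $\|\cdot\|_{s,1}$. The traces of $\d_y^sv_j$ are bounded in $L^2(0,\tau_*)$ uniformly in $j$.
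\item If $\|b\|_{s,1}$ is small, there are smooth compatible data with $\|u(0)\|_{s,1}\lesssim\|b\|_{s,1}$.
\item If $\cE_0$ is small, the solution with data $W_0$ exists for $0\le t\le2$. It provides smooth compatible data for \eqref{lat} at $\tau=1$, with $\|u(1)\|_{s,1}+\sup_j|\psi_j(1)|\lesssim\cE_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Near the $j$th shock, \eqref{lat} is the single-shock problem for \eqref{blaw}, and the curves $\tau=\text{const}$ are lines $t=\text{const}$. For small $\tau_*$ the classical theory thus determines $\sigma_j$, and $v$ for $|\zeta-j|\le\frac14$, independently of $F$. For given $F$ we then find $\kappa$ by integration, and the rest of each $v_j$ by solving a Cauchy problem without boundary. The bound on a cell involves only that cell and its neighbors, so it can be summed over $j$. The map $F\mapsto u$ is Lipschitz into the norm $\sup_\tau\|\cdot\|_{s-1,1}$, with constant $O(\tau_*)$. Hence $F\mapsto g+\mathsf Mu$ is a contraction.

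(2) The matrix $A$ is invertible at $y=0,1$. By \eqref{jets}, we can choose the Taylor series of $v_j$ at these points so that $\d_\tau^mv=0$ there for all $m\ge0$. The compatibility conditions then hold. The coefficients of order less than $s$ are bounded by local $H^s$ norms of $b$. Borel's construction realizes the others at an arbitrarily small cost in $H^s$.

(3) Near the $j$th cell, compare the solution with $\bar W(x-t-x_j+j)$, for which $u=0$. This gives existence up to $t=2$. Let $1+\psi_j(1)$ be the time at which the $j$th shock reaches $x=j+1$. The curve $\tau=1$ has small slope and so is spacelike. The energy estimate on it bounds $|u_j(1)|_s$ by the contributions to $\cE_0-|x_0|$ of a bounded number of neighboring cells. Summing over $j$ concludes the proof.
\end{proof}

\section{Spectral analysis}\label{s:spec}

The linear parts of $\cF$ and $\cR$ at the zero state, with $b=0$, are
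\[
\cF^1=A(v+\psi_\zeta\bar f)+\psi_\tau\bar f,\qquad
\cR^1=E(v+\psi_\zeta\bar f)+(\psi_\tau-\psi_\zeta)\bar R .
\]
Let $\cF^2=\cF-\cF^1$ and $\cR^2=\cR-\cR^1$. Set $\cY=H^k\times\C\times\C^n$, and identify a pair such as $u_j$ or $F_j$ with an element of $\cY$ whose last component is zero. System \eqref{lat} reads
\begin{equation}\label{LN}
\cL(u,\sigma)=N(u,b)+F,
\end{equation}
where
\begin{align*}
\cL(u,\sigma)_j&=\big(\d_\tau v_j+\d_y\cF_j^1-\cR_j^1,\ \ \kappa_j'-\sigma_{j+1}+\sigma_j,\ \ \cF^1_j(0)-\cF^1_{j-1}(1)\big),\\
N(u,b)_j&=\big(\cR^2_j-\d_y\cF^2_j,\ \ 0,\ \ \cF^2_{j-1}(1)-\cF^2_j(0)\big).
\end{align*}
Under the transform $\hat u(\xi)=\sum_ju_je^{-ij\xi}$, the operator $\cL$ becomes $\cT(\d_\tau,\xi)$, where
\[
\cT(\lambda,\xi)=\lambda J+\cT(0,\xi):\cD\times\C\times\C\to\cY,\qquad J(v,\kappa,\sigma)=(v,\kappa,0).
\]

\begin{lemma}\label{fred}
For $\Re\lambda>-\vartheta_k$, both $\cT_0(\lambda,\xi)$ and $\cT(\lambda,\xi)$ are Fredholm of index zero. Conditions {\rm(D1)--(D2)} hold for $\cT$, with the same $\lambda_l$.
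\end{lemma}

\begin{proof}
For $p\ge k$ define a smooth positive weight $\Omega_n$ by
\begin{equation}\label{sonicw}
\frac{\Omega_n'}{\Omega_n}=\frac{(2p-1)\alpha_n'+2\gamma_n-2\vartheta_p}{\alpha_n},
\quad\text{so that}\quad
(\Omega_n\alpha_n)'-2\Omega_n(\gamma_n+p\alpha_n')=-2\vartheta_p\Omega_n .
\end{equation}
The numerator vanishes at $y_*$ by the definition of $\vartheta_p$ in \eqref{kreg}.

Take $p=k$. Differentiate the scalar equation $(\alpha_n\d_y+\lambda+\gamma_n)w=g$ $k$ times and test against $\Omega_n\d_y^k\bar w$. The boundary terms have the good sign because $\alpha_n(0)<0<\alpha_n(1)$. For $\Re\lambda>-\vartheta_k$ we get $\|w\|_{H^k}\le C_\lambda(\|g\|_{H^k}+\|w\|_{H^{k-1}})$. The scalar operator is thus semi-Fredholm on this half-plane. For large real $\lambda$ it is inverted by integration along backward characteristics, which remain in $[0,1]$. So its index is zero.

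Each of the $n-1$ transverse operators $\alpha_i\d_y+\lambda+\gamma_i:H^{k+1}\to H^k$ has index one. In the coordinates $T^{-1}w$, the coupling terms acting on transverse components are compact, and the others are triangular. Hence the interior operator has index $n-1$, and both pencils have index zero.

Now let $\kappa=(e^{i\xi}-1)\eta$, $\sigma=\lambda\eta+\varsigma$, $\psi=\eta(1-\rho+\rho e^{i\xi})$ and
\[
w=v+\psi'\bar f+\psi\bar f_0' .
\]
Using $A\bar f_0'=\bar R$ and $E\bar f_0'=\bar R'$, we find that the first and third components of $\cT(\lambda,\xi)(v,\kappa,\sigma)$ equal $\cT_0(\lambda,\xi)(w,\eta)$ plus a multiple of $\varsigma$. The second equals $(1-e^{i\xi})\varsigma$. For $\xi\ne0$, the two pencils therefore have the same eigenvalues with the same multiplicities. If $\xi=0$ and $\lambda\ne0$, a null vector of $\cT$ has $\kappa=0$, and $\eta=\sigma/\lambda$ gives a null vector of $\cT_0$. Finally, the total multiplicity near $\lambda=0$ is locally constant in $\xi$ for each pencil, so the multiplicities also agree at $\xi=0$.
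\end{proof}

\subsection{Critical modes}
The conserved quantities are given by $\ell_0:\cY\to\C^{r+1}$,
\[
\ell_0(g,h,G)=\Big(P\int_0^1g\,dy+PG,\ h\Big).
\]
Since $P\cR^1=P\cR^2=0$, we have
\begin{equation}\label{cons}
\ell_0\cT(\lambda,0)=\lambda\,\ell_0J,\qquad
\ell_0N_j=H_{j-1}-H_j,\quad H_j:=(P\cF_j^2(1),0).
\end{equation}
For small $\xi$, integrate over a small fixed circle around $0$ to define
\[
Q(\xi)=\frac1{2\pi i}\oint J\,\cT(\lambda,\xi)^{-1}d\lambda,\qquad
\tilde Q(\xi)=\frac1{2\pi i}\oint \cT(\lambda,\xi)^{-1}J\,d\lambda .
\]
These are projections of rank $r+1$, analytic in $\xi$. They satisfy $Q\cT=\cT\tilde Q$, and $J$ maps $\ran\tilde Q$ isomorphically onto $\ran Q$ \cite[Section~IV.1]{GGK}.

Set $\phi(\xi)=\ell_0Q(\xi)$. By \eqref{cons}, $\phi(0)=\ell_0$, which is onto. So for small $\xi$ the map $\phi(\xi)J$ is an isomorphism from $\ran\tilde Q(\xi)$ to $\C^{r+1}$, and
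\begin{equation}\label{Lambda}
\phi(\xi)\cT(\lambda,\xi)=(\lambda-\Lambda(\xi))\,\phi(\xi)J
\end{equation}
for an analytic matrix $\Lambda(\xi)$ with eigenvalues $\lambda_l(\xi)$ and $\Lambda(0)=0$. The matrix $\Lambda(\xi)/\xi$ has distinct eigenvalues at $\xi=0$, so $\Lambda$ is analytically diagonalizable.

Fix a small $\xi_0>0$ and a smooth even cutoff $\chi$, equal to $1$ on $[-\xi_0,\xi_0]$ and supported in $(-2\xi_0,2\xi_0)$. Let $\tilde\chi$ be another such cutoff, equal to $1$ on the support of $\chi$. The \emph{critical amplitudes} of $u$ are the sequence $\Pi u$ given by
\[
\widehat{\Pi u}(\xi)=\chi(\xi)\,\phi(\xi)\hat u(\xi).
\]
The operator $\Pi$ preserves reality. It is a convolution in $j$ with a rapidly decaying kernel of functionals on $H^k\times\R$. Put
\[
\omega_j=(1+|j|)^{-2},\qquad \langle u\rangle_j=\sum_{|i-j|\le1}|u_i|_{k+1}.
\]

\begin{lemma}\label{crit}
Small solutions of \eqref{lat} satisfy
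\begin{equation}\label{ampl}
\d_\tau\widehat{\Pi u}=\Lambda(\xi)\widehat{\Pi u}+i\xi\,\hat\nn+\widehat{\Pi F}.
\end{equation}
Here $\nn=\nn(u,b)$ is real, commutes with translations in $j$, has Fourier support in that of $\chi$, and obeys
\begin{equation}\label{nbound}
\begin{aligned}
|\nn(u,b)|&\lesssim\omega*\big(\langle u\rangle^2+|b_\cdot|_k\big),\\
|\nn(u,b)-\nn(\tilde u,b)|&\lesssim\omega*\big((\langle u\rangle+\langle\tilde u\rangle+|b_\cdot|_k)\langle u-\tilde u\rangle\big).
\end{aligned}
\end{equation}
\end{lemma}

\begin{proof}
Apply $\chi\phi$ to the transform of \eqref{LN}. By \eqref{cons} and \eqref{Lambda}, this gives \eqref{ampl} with
\[
\hat\nn=\chi(\xi)\Big(\frac{\phi(\xi)-\ell_0}{i\xi}\hat N+\frac{e^{-i\xi}-1}{i\xi}\hat H\Big).
\]
Both symbols are smooth, so their kernels are $O(\omega)$. The functions $\cF^2$ and $\cR^2|_{b=0}$ vanish to second order at zero. Also, $H^k(0,1)$ is an algebra, and $\sigma$ is given by \eqref{RH}. The bounds follow.
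\end{proof}

\subsection{Kernel bounds}
Let $G(\tau)$ and $K(\tau)$ be the sequences whose transforms are $\tilde\chi e^{\tau\Lambda}$ and $i\xi\tilde\chi e^{\tau\Lambda}$.

\begin{lemma}\label{kernel}
For $\tau\ge0$ and $1\le q\le\infty$,
\begin{equation}\label{GK}
\|G(\tau)\|_{\ell^q}+(1+\tau)^{1/2}\|K(\tau)\|_{\ell^q}\lesssim(1+\tau)^{-\frac12(1-\frac1q)} .
\end{equation}
For every nonnegative $m\in L^1(\R)$,
\begin{equation}\label{transv}
\sup_{j,\tau}\int_0^\tau\sum_i|K_{j-i}(\tau-\tau')|\,m(i+\tau')\,d\tau'\lesssim\|m\|_{L^1}.
\end{equation}
\end{lemma}

\begin{proof}
Diagonalizing $\Lambda$, we write $K_j(\tau)=\sum_l\int e^{i(j-c_l\tau)\xi}g_l(\tau,\xi)\,d\xi$. By (D2), $\|g_l\|_{L^1_\xi}\lesssim(1+\tau)^{-1}$ and $\|\d_\xi^2g_l\|_{L^1_\xi}\lesssim1$. Hence
\[
|K_j(\tau)|\lesssim\sum_l\big(1+\tau+(j-c_l\tau)^2\big)^{-1}.
\]
The same argument bounds $G$, with an extra factor $(1+\tau)^{1/2}$. This gives \eqref{GK}. Substituting $z=i+\tau'$, we bound the integral in \eqref{transv} by a multiple of
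\[
\sum_l\int_\R m(z)\sum_i\Big(1+\big(j-c_l(\tau-z)-(1+c_l)i\big)^2\Big)^{-1}dz .
\]
By (N), the sum over $i$ is bounded uniformly in $j,\tau,z$.
\end{proof}

\section{Damping estimates}\label{s:damp}

We estimate a solution, and a difference of solutions, at the same time. Consider two solutions $(u,b,F)$ and $(\tilde u,\tilde b,\tilde F)$ of \eqref{lat} on an interval starting at $\tau=0$. Assume that all six quantities have $\|\cdot\|_{s,1}$ norm at most $\eps$ there. Set $d=u-\tilde u$. We treat two cases:
\begin{itemize}
\item[(I)] $p=s$, $(\tilde u,\tilde b,\tilde F)=0$, and $u$ has the regularity in Lemma~\ref{local}(1);
\item[(II)] $p=s-1$ and $\tilde b=b$.
\end{itemize}
In both, $p\ge k+1\ge2$ and $|\tilde u_j|_{p+1}\le\eps$. Each $d_j$ has at least $p+1$ derivatives, which justifies the computations below.

For small $\mu>0$ let $\varpi(x)=(1+\mu|x|)^{-2}$, and put
\[
\|d\|_{p,\varpi}^2=\sum_j\varpi(j)^2|d_j|_p^2,\qquad
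\beta(\tau)=\sum_i\varpi(i-\tau)\|b-\tilde b\|_{H^p(i,i+1)} .
\]
Then $\|(b_j-\tilde b_j)_j\|_{p,\varpi}\lesssim\beta$ and $|\beta'|\le2\mu\beta$.

\subsection{Nonlinear damping estimate}

\begin{proposition}\label{damp}
There are $\theta_0\in(0,\vartheta_k)$ and $C_0$ such that, for all sufficiently small $\eps$ and $\mu$,
\begin{multline}\label{dampest}
\|d(\tau)\|_{p,\varpi}\le C_0e^{-\theta_0\tau}\big(\|d(0)\|_{p,\varpi}+\beta(0)\big)\\
+C_0\int_0^\tau e^{-\theta_0(\tau-\tau')}\big(\|d\|_{0,\varpi}+\|F-\tilde F\|_{p,\varpi}+\beta\big)(\tau')\,d\tau' .
\end{multline}
Moreover, for every $\xi$, solutions $u\in C(H^k\times\C)$ of $\cT(\d_\tau,\xi)(u,\sigma)=0$ satisfy
\begin{equation}\label{lindamp}
|u(\tau)|_k\le C_0e^{-\theta_0\tau}|u(0)|_k+C_0\int_0^\tau e^{-\theta_0(\tau-\tau')}|u(\tau')|_0\,d\tau' .
\end{equation}
\end{proposition}

\begin{proof}
\emph{Diagonalization.} On the $j$th cell let $w=v_j-\tilde v_j$. By \eqref{quasi},
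\[
(\d_\tau+\cA\d_y)w=\cH-\tilde\cH-(\cA-\tilde\cA)\d_y\tilde v_j+F_j^v-\tilde F_j^v .
\]
Write $\mathsf r$ for any term whose $L^2(0,1)$ norm is at most a constant times
\[
\eps|d_j|_p+\sum_{|i-j|\le1}|d_i|_{p-1}+|F_j-\tilde F_j|_p+|b_j-\tilde b_j|_p .
\]
The product and commutator estimates in $H^p(0,1)$, together with \eqref{RH}, give
\[
(\d_\tau+\cA\d_y)\d_y^pw=(E-(p+1)A')\d_y^pw+\mathsf r,\qquad
(\d_\tau+\cA\d_y)\d_y^{p-1}w=\mathsf r .
\]
Diagonalize $\cA=T^u\alpha^u(T^u)^{-1}$, with $T^u-T$ and $\alpha^u-\alpha$ of size $O(\eps)$ in $C^1$ as functions of $(y,\tau)$. The matrix
\[
\Gamma=T^{-1}((AT)'-ET)+p\,T^{-1}A'T
\]
has diagonal part $\gamma+p\alpha'$. Let $M$ be the off-diagonal matrix with entries $\Gamma_{ii'}/(\alpha_i-\alpha_{i'})$, so that $\alpha M-M\alpha$ is the off-diagonal part of $\Gamma$. Then
\[
z=(T^u)^{-1}\d_y^pw+MT^{-1}\d_y^{p-1}w
\]
solves
\begin{equation}\label{zeq}
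(\d_\tau+\alpha^u\d_y+\gamma+p\alpha')z=\mathsf r .
\end{equation}
This change of unknown, also used in \cite{Ba}, replaces the compensator of \cite{RZ}.

\smallskip
\emph{Weights.} Take $S=\diag(S_i)$ from (D0). Choose $\vartheta\in(0,\vartheta_k)$ so small that $\|SB_\vartheta S^{-1}\|<1$, where $B_\vartheta=\diag(e^{-\int_0^1(\gamma_i-\vartheta)/|\alpha_i|})\mathsf C$. For $i<n$ set
\[
\Omega_i(y)=S_i^2|\alpha_i(y)|^{2p-1}\exp\Big(2\int_{y_i^{\rm out}}^y\frac{\gamma_i-\vartheta}{\alpha_i}\Big).
\]
Then $(\Omega_i\alpha_i)'-2\Omega_i(\gamma_i+p\alpha_i')=-2\vartheta\Omega_i$. Take $\Omega_n$ from \eqref{sonicw}, with $\Omega_n(0)$ to be chosen. Since $\vartheta_p\ge\vartheta_k>\vartheta$, equation \eqref{zeq} yields
\begin{equation}\label{cell}
\frac d{d\tau}\sum_i\int_0^1\Omega_iz_i^2
\le-(2\vartheta-C\eps)\sum_i\int_0^1\Omega_iz_i^2+C\|z\|_{L^2}\|\mathsf r\|_{L^2}
-\sum_i\Omega_i\alpha_i^uz_i^2\Big|_0^1 .
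\end{equation}

\smallskip
\emph{Boundary terms.} Consider the $j$th shock. Values at $0$ now refer to cell $j$, and values at $1$ to cell $j-1$. Let $\mathsf t_j$ be the sum of the moduli, at this shock, of the derivatives of order less than $p$ of $v-\tilde v$ and $b-\tilde b$.

Differentiate $\mathcal B=0$ $p$ times in $\tau$, use \eqref{jets}, and subtract the same identity for $\tilde u$. The traces of $\d_y^p\tilde v$ are $O(\eps)$. So, modulo $[\bar f_0]$,
\[
(A^{p+1}\d_y^pw)(0)-(A^{p+1}\d_y^pw)(1)=O\big(\eps|\d_y^pw(0)|+\eps|\d_y^pw(1)|+\mathsf t_j\big).
\]
Put $Z_i=\alpha_i^pz_i$, and let $|Z|$ be the norm of all $2n$ traces. By \eqref{refl} and (H2),
\begin{equation}\label{Zin}
Z^{\rm in}=\mathsf CZ^{\rm out}+O\big(|Z_n(0)|+|Z_n(1)|+\eps|Z|+\mathsf t_j\big).
\end{equation}
Multiply \eqref{cell} by $\varpi(j)^2$ and sum over $j$. Since $\varpi(j-1)/\varpi(j)=1+O(\mu)$, the boundary terms at the $j$th shock equal $\varpi(j)^2$ times
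\[
\big|S\diag\big(e^{-\int_0^1(\gamma_i-\vartheta)/|\alpha_i|}\big)Z^{\rm in}\big|^2-|SZ^{\rm out}|^2
-\sum_{y=0,1}(\Omega_n|\alpha_n|z_n^2)(y)+O(\eps+\mu)|Z|^2 .
\]
Insert \eqref{Zin} and use $\|SB_\vartheta S^{-1}\|<1$. If we take $\Omega_n(0)$ large, and then $\eps$ and $\mu$ small, this expression is at most $C\mathsf t_j^2$.

\smallskip
\emph{Conclusion.} For a large fixed $C_1$, the functional
\[
\cE=\sum_j\varpi(j)^2\Big(\sum_i\int_0^1\Omega_iz_i^2+C_1|d_j|_0^2\Big)
\]
is equivalent to $\|d\|_{p,\varpi}^2$. The time derivative of $|d_j|_0^2$ is bounded directly from \eqref{lat}. For any $\delta>0$, both $|d_j|_{p-1}$ and the traces of order less than $p$ are at most $\delta|d_j|_p+C_\delta|d_j|_0$. Hence, for some $\theta_0>0$,
\[
\cE'\le-2\theta_0\cE+C\cE^{1/2}\big(\|d\|_{0,\varpi}+\|F-\tilde F\|_{p,\varpi}+\beta\big)+C\beta^2 .
\]
Gronwall's lemma for $(\cE+\beta^2)^{1/2}$ gives \eqref{dampest}.

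For \eqref{lindamp}, repeat the computation on one cell, with $\eps=0$ and $p=k$. The factor $e^{-i\xi}$ in the boundary condition has modulus one, and $\sigma$ is bounded by traces of order zero. The estimate extends from smooth solutions by density.
\end{proof}

\subsection{An observability inequality}
The next lemma bounds the $L^2$ norm in \eqref{dampest} by the critical amplitudes. It measures the residual only in $L^2$, and so involves no compatibility condition.

\begin{lemma}\label{obs}
Let $p\ge k+1$. There is $\theta_1\in(0,\theta_0)$ such that for each $\delta>0$ there are $L,C_\delta$ for which
\[
\|u(L)\|_{0,2}\le\delta\int_0^Le^{-\theta_1(L-\tau)}\|u\|_{p,2}\,d\tau
+C_\delta\int_0^L\big(\|\cL(u,\sigma)\|_{0,2}+\|\Pi u\|_{\ell^2}\big)\,d\tau
\]
whenever $u$ is continuous for $\|\cdot\|_{p,2}$ and $C^1$ for $\|\cdot\|_{0,2}$ on $[0,L]$, and $\sigma\in C([0,L];\ell^2)$.
\end{lemma}

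\begin{proof}
\emph{Choice of $\theta_1$.} Let $\lambda$ be an eigenvalue of $\cT(\cdot,\xi)$ with $\Re\lambda\ge-\theta_0/2$. Applying \eqref{lindamp} to the corresponding solution $e^{\lambda\tau}u$ gives $|u|_k\lesssim|u|_0$. Since $|\lambda||u|_0\lesssim|u|_1$, these eigenvalues lie in a bounded set. The set where $\cT$ is not invertible is closed. By (D1) we can therefore choose $\theta_1<\theta_0/4$ so that every eigenvalue with $\Re\lambda\ge-2\theta_1$ is one of the $\lambda_l(\xi)$, with $|\xi|\le\xi_0$.

\smallskip
\emph{Uniqueness.} Fix $\xi$. We claim that a solution of $\cT(\d_\tau,\xi)(u,\sigma)=0$ on $(-\infty,0)$ vanishes if
\begin{equation}\label{ancient}
\int_{-\infty}^0e^{\theta_1\tau}|u|_k\,d\tau<\infty,\qquad \chi(\xi)\phi(\xi)u\equiv0 .
\end{equation}
After mollifying in time, we may assume that $u$ is smooth in $\tau$ with values in $H^k\times\C$ and that $|u(\tau)|_k\le Ce^{\theta_1|\tau|}$. Then $u(\tau)$ lies in the closed subspace $\cX$ of data satisfying the compatibility conditions of order less than $k$.

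The linear problem has a noncharacteristic, strictly dissipative boundary, and $\sigma$ is a function of the traces. By the standard theory \cite{RM}, it defines a $C_0$ semigroup on $\cX$. For fixed $\tau$, the integral in \eqref{lindamp} is a seminorm of $u(0)$ for which the unit ball of $\cX$ is totally bounded, by the Arzel\`a--Ascoli theorem. The image of that ball at time $\tau$ is thus covered by finitely many balls of radius $3C_0e^{-\theta_0\tau}$. By Nussbaum's formula \cite{Nu}, the essential growth bound is at most $-\theta_0$.

It follows \cite[Section~V.3]{EN} that $\cX=\cX_1\oplus\cX_2$, with both spaces invariant. The space $\cX_1$ is the finite-dimensional sum of the generalized eigenspaces with $\Re\lambda\ge-2\theta_1$, and the growth bound on $\cX_2$ is less than $-2\theta_1$. Propagating from times tending to $-\infty$ shows that the $\cX_2$ component of $u$ is zero. If $\cX_1\ne\{0\}$, then $\chi(\xi)=1$ and $\cX_1\subset J\ran\tilde Q(\xi)$. The map $\phi(\xi)$ is injective on this space, so $u=0$.

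\smallskip
\emph{Compactness.} By the theorems of Plancherel and Minkowski, it suffices to prove the inequality at each $\xi$, with $L$ and $C_\delta$ independent of $\xi$. Suppose that this fails for some $\delta$. Then there are $\xi_m\to\xi$ and $(u^m,\sigma^m)$ on $[-m,0]$, with $m\to\infty$, such that $|u^m(0)|_0=1$ and
\[
\delta\int_{-m}^0e^{\theta_1\tau}|u^m|_p\,d\tau
+m\int_{-m}^0\big(|\cT(\d_\tau,\xi_m)(u^m,\sigma^m)|_0+|(\chi\phi)(\xi_m)u^m|\big)\,d\tau\le1 .
\]
The third component of $\cT$ expresses $\sigma^m$ through the traces of $u^m$ and the residual. So on each bounded interval, $u^m$ is bounded in $L^1(H^p\times\C)$ and $\d_\tau u^m$ is bounded in $L^1(L^2\times\C)$. By the Aubin--Lions--Simon lemma \cite[Corollary~4]{Si}, a subsequence converges in $L^1(H^{p-1}\times\C)$ on all such intervals.

Since $p-1\ge1$, the equations show that $\sigma^m$ converges in $L^1$ and $\d_\tau u^m$ converges in $L^1(L^2\times\C)$ there. Hence $u^m(0)$ converges in $L^2\times\C$. The limit solves the homogeneous problem, satisfies \eqref{ancient} because $p-1\ge k$, and has $|u(0)|_0=1$. This contradicts the claim.
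\end{proof}

\subsection{Slaving to critical modes}

\begin{proposition}\label{slave}
There is $\theta>0$ such that, for small $\eps$, in cases {\rm(I)} and {\rm(II)} and for $1\le q\le\infty$,
\begin{multline*}
\|d(\tau)\|_{p,q}\lesssim e^{-\theta\tau}\|d(0)\|_{p,q}+\|b-\tilde b\|_{p,1}\\
+\int_0^\tau e^{-\theta(\tau-\tau')}\big(\|\Pi d\|_{\ell^q}+\|F-\tilde F\|_{p,q}\big)(\tau')\,d\tau' .
\end{multline*}
\end{proposition}

\begin{proof}
Set $Y=\|d\|_{p,\varpi}$, $Y_0=Y(0)+\beta(0)$ and
\[
g=\|\varpi\Pi d\|_{\ell^2}+\|F-\tilde F\|_{p,\varpi}+\beta .
\]
We have $|\varpi(i)-\varpi(j)|\lesssim\mu(1+|i-j|)^2\varpi(i)$. The commutators of $\varpi$ with $\cL$ and $\Pi$ are therefore $O(\mu)$. Using \eqref{LN} and \eqref{RH}, we get
\[
\|\cL(\varpi d,\varpi(\sigma-\tilde\sigma))\|_{0,2}+\|\Pi(\varpi d)\|_{\ell^2}\le C(\eps+\mu)Y+Cg,
\]
with $C$ independent of $\eps$ and $\mu$. Fix $\delta$ with $2\delta C_0\le\theta_1^2/16$, and take $L,C_\delta$ from Lemma~\ref{obs}. Then fix $\mu$, and restrict $\eps$, so that $CC_\delta(\eps+\mu)e^{\theta_1L}\le\delta$.

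Let $\mathsf e(\tau)=e^{-\theta_1\tau}$, and let $\star$ denote convolution on $[0,\tau]$. For $\tau\ge L$, Lemma~\ref{obs} on $[\tau-L,\tau]$ gives
\[
\|d\|_{0,\varpi}\le2\delta\,\mathsf e\star Y+C\,\mathsf e\star g+CY_0\,\mathsf e .
\]
For $\tau\le L$ the same bound follows from \eqref{dampest} and Gronwall's lemma. Inserting it in \eqref{dampest}, we obtain
\[
Y\le2\delta C_0\,\mathsf e\star\mathsf e\star Y+CY_0(\mathsf e+\mathsf e\star\mathsf e)+C(\mathsf e+\mathsf e\star\mathsf e)\star g .
\]
The sum of the positive convolution powers of $a^2\,\mathsf e\star\mathsf e$ is $a\sinh(a\tau)\,\mathsf e(\tau)$. Here $a^2=2\delta C_0\le\theta_1^2/16$. Thus, with $\theta=\theta_1/2$,
\[
Y(\tau)\lesssim e^{-\theta\tau}Y_0+\int_0^\tau e^{-\theta(\tau-\tau')}g(\tau')\,d\tau' .
\]

The same estimate holds with the weight centered at any $j$. Its left side then dominates $|d_j(\tau)|_p$. On its right side, each weighted $\ell^2$ norm is at most the weighted $\ell^1$ norm, which is a convolution with the summable sequence $\varpi$. The sum over $j$ of the terms containing $\beta$ is $O(\|b-\tilde b\|_{p,1})$. Young's inequality completes the proof.
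\end{proof}

\section{Nonlinear stability}\label{s:nonlin}

\subsection{The time-periodic solution}\label{s:defect}

\begin{proof}[Proof of Theorem~\ref{main}(1)]
The sequence $(b_j)$ is invariant under $(\cS u)_j(\tau)=u_{j-1}(\tau+1)$. We seek a solution of \eqref{lat}, with $F=0$, such that $\cS u=u$. Let $\cP$ be the Banach space of continuous $a:\R\to\ell^1(\Z;\R^{r+1})$ with $\cS a=a$, under the supremum norm.

\smallskip
\emph{The problem with feedback.} Choose a linear map $\mathbf e$ from $\R^{r+1}$ into $C_c^\infty((\frac13,\frac23);\R^n)\times\R$ with $\ell_0\mathbf e=\Id$, and let $\cV$ be its range. Let $\Xi$ be the convolution operator with symbol $\chi\,\mathbf e\,(\phi\,\mathbf e)^{-1}$. It is well defined because $\xi_0$ is small, and $\Pi\Xi$ has symbol $\chi^2$. For small $a\in\cP$, consider \eqref{lat} with
\begin{equation}\label{feedback}
F=\Xi(a-\Pi u).
\end{equation}
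Equation \eqref{ampl} becomes
\begin{equation}\label{ampl2}
\d_\tau\widehat{\Pi u}=(\Lambda-\chi^2)\widehat{\Pi u}+\chi^2\hat a+i\xi\hat\nn .
\end{equation}
On the support of $\tilde\chi$, the numbers $\Re\lambda_l-\chi^2$ are uniformly negative. After decreasing $\theta$, the symbol $\tilde\chi e^{\tau(\Lambda-\chi^2)}$ is thus $O(e^{-\theta\tau})$ in $H^1_\xi$, and its kernel is $O(e^{-\theta\tau})$ in $\ell^1$.

Take two solutions with targets $a$ and $\tilde a$, in case (I) with $\tilde a=0$ or in case (II). By \eqref{ampl2} and \eqref{nbound},
\[
\|\Pi d(\tau)\|_{\ell^1}\lesssim e^{-\theta\tau}\|d(0)\|_{p,1}+\|a-\tilde a\|_\cP+\|b-\tilde b\|_{s,1}
+\eps\int_0^\tau e^{-\theta(\tau-\tau')}\|d\|_{p,1}\,d\tau' .
\]
Also $\|F-\tilde F\|_{p,1}\lesssim\|a-\tilde a\|_\cP+\|\Pi d\|_{\ell^1}$. We insert these bounds in Proposition~\ref{slave} and absorb the term of order $\eps$ as in its proof. This gives
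\begin{equation}\label{contract}
\|d(\tau)\|_{p,1}\lesssim e^{-\theta\tau/2}\|d(0)\|_{p,1}+\|a-\tilde a\|_\cP+\|b-\tilde b\|_{s,1}.
\end{equation}

Start from the data of Lemma~\ref{local}(2). By Lemma~\ref{local}(1) and case (I) of \eqref{contract}, the solution $u$ is global, with $\|u\|_{s,1}\lesssim\|a\|_\cP+\|b\|_{s,1}$. The sequence $\cS u$ solves the same problem. By case (II), $\|(\cS u-u)(\tau)\|_{s-1,1}$ decays exponentially. Hence $\cS^mu$ converges as $m\to\infty$, locally uniformly in $\tau\in\R$, to a solution $u[a]$ of \eqref{lat}, \eqref{feedback} with $\cS u[a]=u[a]$. By lower semicontinuity and \eqref{contract}, for all $\tau$,
\begin{equation}\label{ua}
\|u[a]\|_{s,1}\lesssim\|a\|_\cP+\|b\|_{s,1},\qquad
\|u[a]-u[\tilde a]\|_{s-1,1}\lesssim\|a-\tilde a\|_\cP .
\end{equation}

\smallskip
\emph{Removing the feedback.} We have $e^{i\xi}-e^{\lambda_l(\xi)}=i(1+c_l)\xi+O(\xi^2)$. By (N), the symbol $i\xi\tilde\chi(e^{i\xi}-e^{\Lambda})^{-1}$ is smooth when $\xi_0$ is small. So
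\[
\widehat{\cK\nn}(\tau)=i\xi\tilde\chi\,(e^{i\xi}-e^\Lambda)^{-1}\int_0^1e^{(1-\tau')\Lambda}\,\hat\nn(\tau+\tau')\,d\tau'
\]
defines a bounded operator $\cK$ on $\cP$. Elements of $\cP$ satisfy $\hat\nn(\tau+1)=e^{i\xi}\hat\nn(\tau)$. Therefore $a=\cK\nn$ solves $\d_\tau\hat a=\Lambda\hat a+i\xi\tilde\chi\hat\nn$.

Consider the map $a\mapsto\cK\nn(u[a],b)$ on the ball of radius $C_2\|b\|_{s,1}$ in $\cP$. By \eqref{nbound} and \eqref{ua}, it is a contraction of this ball if $C_2$ is large and $\|b\|_{s,1}$ is small. Let $a$ be its fixed point, and let $u^b=u[a]$. By \eqref{ampl2}, the difference $e=\Pi u^b-a$ solves $\d_\tau\hat e=(\Lambda-\chi^2)\hat e$. It is bounded for $\tau\in\R$, so it vanishes. Thus $F=0$, and $\|u^b\|_{s,1}\lesssim\|b\|_{s,1}$.

\smallskip
\emph{The phase.} By invariance, $\sigma_j^b(\tau)=\sigma_0^b(j+\tau)$, so $\|\sigma_0^b\|_{L^1(\R)}\lesssim\|b\|_{s,1}$. Set $\psi_j^b(\tau)=\int_{-\infty}^{j+\tau}\sigma_0^b$. Both $\psi^b_{j+1}-\psi^b_j$ and $\kappa_j^b$ are functions of $j+\tau$. They have the same derivative and tend to zero as $j\to\infty$, so they are equal. Hence \eqref{straight} defines a solution $W^b$ of \eqref{blaw} with the stated bounds. Its shape and phase are invariant under $(\zeta,\tau)\mapsto(\zeta-1,\tau+1)$, which means that $W^b(x,t+1)=W^b(x,t)$.
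\end{proof}

\subsection{Nonlinear iteration}

\begin{proof}[Proof of Theorem~\ref{main}(2)]
Lemma~\ref{local}(3) provides data at $\tau=1$. Applying $\cS$, we may start at $\tau=0$ instead. Let $u$ be the solution of \eqref{lat} with $F=0$. We work on the maximal interval on which $\|u\|_{s,1}\le\eps$, with $\eps$ fixed as in Proposition~\ref{slave}. Put $d=u-u^b$ and
\[
\mathsf Z(\tau)=\sup_{0\le\tau'\le\tau}\Big(\|d(\tau')\|_{s-1,1}+(1+\tau')^{1/2}\|d(\tau')\|_{s-1,\infty}\Big).
\]
By invariance under $\cS$, we can write $\langle u^b(\tau)\rangle_j+|b_j(\tau)|_k=m(j+\tau)$. The function $m$ satisfies $\sum_jm(j+\tau)\lesssim\cE_0$ for all $\tau$, and hence $\|m\|_{L^1}\lesssim\cE_0$. By Lemma~\ref{crit},
\[
|\Pi d(\tau)|\lesssim|G(\tau)|*|\Pi d(0)|+\omega*\int_0^\tau|K(\tau-\tau')|*(g_1+g_2)(\tau')\,d\tau',
\]
where $(g_1)_j=\langle d\rangle_j^2$ and $(g_2)_j=m(j+\tau')\langle d\rangle_j$. Since $s-1\ge k+1$, for $\tau'\le\tau$ and $\mathsf Z=\mathsf Z(\tau)$ we have
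\[
\|g_1+g_2\|_{\ell^1}\lesssim(\mathsf Z+\cE_0)\mathsf Z\,(1+\tau')^{-1/2},\qquad
\|g_1\|_{\ell^\infty}\lesssim\mathsf Z^2(1+\tau')^{-1}.
\]

In $\ell^1$, \eqref{GK} bounds the integral by a multiple of
\[
(\mathsf Z+\cE_0)\mathsf Z\int_0^\tau(1+\tau-\tau')^{-1/2}(1+\tau')^{-1/2}d\tau'\lesssim(\mathsf Z+\cE_0)\mathsf Z .
\]
In $\ell^\infty$, we split it into three parts.
\begin{itemize}
\item On $[0,\tau/2]$, use $\|K(\tau-\tau')\|_{\ell^\infty}\lesssim(1+\tau)^{-1}$ and the $\ell^1$ bound on $g_1+g_2$.
\item For $g_1$ on $[\tau/2,\tau]$, use $\|K(\tau-\tau')\|_{\ell^1}\lesssim(1+\tau-\tau')^{-1/2}$ and the $\ell^\infty$ bound on $g_1$.
\item For $g_2$ on $[\tau/2,\tau]$, use $\langle d\rangle_j\lesssim\mathsf Z(1+\tau)^{-1/2}$ and \eqref{transv}.
\end{itemize}
Each part is $O\big((\mathsf Z+\cE_0)\mathsf Z(1+\tau)^{-1/2}\big)$. Altogether,
\[
\|\Pi d(\tau)\|_{\ell^1}+(1+\tau)^{1/2}\|\Pi d(\tau)\|_{\ell^\infty}\lesssim\cE_0+(\mathsf Z+\cE_0)\mathsf Z .
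\]
Case (II) of Proposition~\ref{slave}, with $q=1$ and $q=\infty$, now gives
\[
\mathsf Z\lesssim\cE_0+(\mathsf Z+\cE_0)\mathsf Z .
\]
The function $\mathsf Z$ is continuous and $\mathsf Z(0)\lesssim\cE_0$. So $\mathsf Z\lesssim\cE_0$ when $\cE_0$ is small. Case (I) then gives
\[
\|u(\tau)\|_{s,1}\lesssim\cE_0+\sup_{\tau'\le\tau}\|\Pi u^b+\Pi d\|_{\ell^1}\lesssim\cE_0 .
\]
For small $\cE_0$ this stays below $\eps/2$, and the solution is global by Lemma~\ref{local}(1).

Define $\psi_j$ by $\psi_j'=\sigma_j$, with the initial value from Lemma~\ref{local}(3). Then $\psi_{j+1}-\psi_j=\kappa_j$ at all times. For fixed $\tau$, $\psi_j(\tau)-\psi_j(0)\to0$ as $j\to\infty$. Hence
\[
\sup_j|\psi_j(\tau)|\le\sup_j|\psi_j(0)|+\|\kappa(\tau)\|_{\ell^1}\lesssim\cE_0 .
\]
Since $\psi$ and $\nabla\psi$ are small, the change of variables in \eqref{straight} is invertible and defines the global solution $W$. Its jumps are close to that of $\bar W$, so they are Lax shocks. Finally, $V$ and $\nabla\psi$ are smooth functions of $(y,u,\sigma)$. Thus \eqref{decay} follows from the bound on $\mathsf Z$ by interpolation between $\ell^1$ and $\ell^\infty$.
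\end{proof}

\section{The Richard--Gavrilyuk equations}\label{s:RG}

In the notation of \cite{RYZ}, the model (RG4) is
\begin{equation}\label{RG4}
\begin{aligned}
\d_th+\d_x(hU)&=0,\\
\d_t(hU)+\d_x(hU^2+p)&=\hat gh-C|U|U,\\
\d_t(hE)+\d_x(hUE+pU)&=(\hat gh-C_f|U|U)U,\\
\d_t(h\varphi)+\d_x(hU\varphi)&=0 .
\end{aligned}
\end{equation}
Here $h$ is the depth, $U$ the velocity, $\varphi$ the bottom enstrophy and $S$ the total enstrophy. The numbers $g',\hat g,C_f,C_t$ are constants, and
\[
E=\tfrac12(U^2+g'h+Sh^2),\qquad p=\tfrac12g'h^2+Sh^3,\qquad C=C_t+(C_f-C_t)\frac\varphi S .
\]
The model (RG3) consists of the first three equations with $\varphi$ constant. In the mass coordinate $m$, defined by $dm=h\,dx-hU\,dt$, system \eqref{RG4} becomes $\d_t\varphi=0$ together with
\begin{equation}\label{RGL}
\begin{aligned}
\d_t(1/h)-\d_mU&=0,\\
\d_tU+\d_mp&=\hat g-C|U|U/h,\\
\d_tE+\d_m(pU)&=(\hat g-C_f|U|U/h)U .
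\end{aligned}
\end{equation}

Consider a roll wave with $\bar h,\bar U,\bar S>0$. Its speed in the mass coordinate is the nonzero constant $\bar h(c-\bar U)$, and its bottom enstrophy is a constant $\bar\varphi$ \cite{RYZ}. We have $n=3$ and $r=1$, so (D0) is the high-frequency spectral stability condition.

\begin{corollary}\label{RGcor}
\begin{enumerate}
\item A roll wave of {\rm(RG3)} that satisfies {\rm(H1)--(H2)} and {\rm(D0)--(D2)} is nonlinearly stable for {\rm(RG3)}, in the sense of Theorem~\ref{main}(2) and Remark~\ref{homrmk}.
\item Suppose that the wave satisfies these conditions and {\rm(N)} as a solution of \eqref{RGL} with $\varphi=\bar\varphi$. Take piecewise smooth compatible data for {\rm(RG4)}, written in the mass coordinate, and set $b=\varphi|_{t=0}-\bar\varphi$. If $\cE_0$ is small, then the solution of {\rm(RG4)} is global, and no shock is created or lost. Moreover $(1/h,U,E)$ converges, in the sense of \eqref{decay}, to a time-periodic solution of \eqref{RGL} that depends only on $b$.
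\end{enumerate}
\end{corollary}

\begin{proof}
The first assertion is the case $b\equiv0$ of the theorem.

For the second, the change to mass coordinates preserves piecewise smooth weak solutions whose depth is bounded above and away from zero. The shocks move in the variable $m$, so the compatibility conditions for $\d_t\varphi=0$ say that $b$ is smooth across them. Thus $\varphi=\bar\varphi+b(m)$ for all time. In the unknown $W=(1/h,U,E)$,
\[
S=\frac{2E-U^2-g'h}{h^2},\qquad p=h(2E-U^2)-\tfrac12g'h^2 .
\]
Hence $\varphi$ enters \eqref{RGL} only through the coefficient $C$ in the source. So \eqref{RGL} has the form \eqref{blaw}, and Theorem~\ref{main} applies.
\end{proof}

\begin{remark}
In the mass coordinate, the $\varphi$ mode has speed zero. Condition {\rm(N)} therefore says that the three low-frequency speeds of {\rm(RG4)} are distinct, just as {\rm(D2)} requires of the two speeds of {\rm(RG3)}.
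\end{remark}

\section{Discussion and open problems}\label{s:disc}

For the Richard--Gavrilyuk models, nonlinear stability of a roll wave is now reduced to conditions on its eigenvalue problem. A rigorous verification of those conditions on a range of physical parameters is the natural next step.

Several cases lie outside our argument. If (N) fails, a modulation wave stays at the inhomogeneity, and both \eqref{transv} and the boundedness of $\cK$ are lost. If $b$ has different limits at $\pm\infty$, one expects a time-periodic solution joining two different roll waves. It would also be of interest to identify the leading term in \eqref{decay} with a solution of a viscous Whitham system, as \cite{JNRZ} does for smooth waves, and to allow perturbations that contain small additional shocks.

\appendix

\section{A spectrally stable roll wave}\label{s:example}

We show that the hypotheses of Theorem~\ref{main} can be met. We work in the frame of the wave, with cell $(-1,1)$. A change of frame then gives $c\ne0$ and (N).

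Let $\mathbf p(y)=(y^2,y^3-y)$. Define $\mathbf q:\R\to\R^2$ by $\mathbf q'(y)=(1-3y^2,2y)+\pi_0(y)\mathbf p'(y)$, where the polynomial $\pi_0$ is chosen so that
\[
\int_{-1}^1\mathbf q'\,dy=(2,-2),\qquad\int_{-1}^1y\,\mathbf q'\,dy=0 .
\]
This is possible because the four components of $\mathbf p'$ and $y\mathbf p'$ are linearly independent. Note that $\det(\mathbf p',\mathbf q')=|\mathbf p'|^2>0$. For $W=(z,u)$ and $0<\delta<1$, set
\begin{gather*}
f_0=\mathbf p(z)+\mathbf q(u),\qquad f=-\mathbf p(z)+\delta\int_0^uy\,\mathbf q'(y)\,dy,\\
R=-\mathbf p'(z)+\big(\delta u+(1+\delta u)(z-u)\big)\mathbf q'(u).
\end{gather*}
Near $z=u$, smooth solutions satisfy
\[
z_t-z_x=-1,\qquad u_t+\delta uu_x=\delta u+(1+\delta u)(z-u).
\]
The $2$-periodic extension of $z=u=y$, $|y|<1$, is a stationary weak solution, since $[\bar f]=0$.

\begin{proposition}
For small $\delta$, this wave satisfies {\rm(H1)--(H2)} and {\rm(D0)--(D2)}, with $n=2$, $r=0$ and $k=1$.
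\end{proposition}

\begin{proof}
We have $T=(\mathbf p',\mathbf q')$, $\alpha=\diag(-1,\delta y)$ and $\gamma=\diag(0,1+\delta y)$. This gives (H1) and \eqref{kreg}. Next, $[\bar f_0]=(-2,2)$, $(AT_1)(1)=(-2,-2)$ and $(AT_1)(-1)=(2,-2)$. So (H2) holds and $B=0$.

In the coordinates $T^{-1}w$, the interior eigenvalue equations are
\[
\lambda w_1=w_1',\qquad \lambda w_2+\delta yw_2'=(1+\delta y)(w_1-w_2).
\]
For $\Re\lambda>-1$, their $H^1$ solutions are the multiples of $e^{\lambda y}(1,(1+\lambda)^{-1})$. Put
\[
h_\pm(\lambda)=-\mathbf p'(\pm1)\pm\frac{\delta}{1+\lambda}\,\mathbf q'(\pm1),
\]
so that $[\bar R]=h_-(0)-h_+(0)$. The eigenvalues with $\Re\lambda\ge-\frac12$ are the roots, with multiplicity, of
\[
e^{2\lambda-i\xi}=\Theta_\delta(\lambda):=
\frac{\det(\lambda[\bar f_0]-[\bar R],h_-(\lambda))}{\det(\lambda[\bar f_0]-[\bar R],h_+(\lambda))}
=\frac{8+O(\delta|1+\lambda|)}{8(1+\lambda)+O(\delta|1+\lambda|)} .
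\]
Thus $\Theta_\delta\to(1+\lambda)^{-1}$ uniformly on this half-plane as $\delta\to0$. Also $\Theta_\delta$ is real on the real axis, and $\Theta_\delta(0)=1$.

The function $t\mapsto|\Theta_\delta(it)|^2$ is even, equals $1$ at $t=0$, and is $C^2$-close to $(1+t^2)^{-1}$. For small $\delta$ it is therefore less than $1$ when $t\ne0$. By the maximum principle, $|\Theta_\delta(\lambda)|<1$ for $\Re\lambda\ge0$, $\lambda\ne0$. This proves (D1).

Near the origin, the equation reads $2\lambda-\log\Theta_\delta(\lambda)=i\xi$. For $\delta=0$ it has the simple root $\lambda=i\xi/3-\xi^2/54+O(\xi^3)$. Condition (D2) follows by continuity.
\end{proof}

\begin{thebibliography}{JNRYZ}

\bibitem[ABYZ]{ABYZ} J. Alexopoulos, J. B\"arlin, Z. Yang and K. Zumbrun, \emph{Stability of discontinuous shock profiles of general relaxation systems}, arXiv:2612.24679.

\bibitem[BLR]{BLR} C. Bardos, G. Lebeau and J. Rauch, \emph{Sharp sufficient conditions for the observation, control, and stabilization of waves from the boundary}, SIAM J. Control Optim. 30 (1992).

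\bibitem[Ba]{Ba} J. B\"arlin, \emph{Nonlocalized damping estimates for hyperbolic systems of balance laws in one space dimension}, arXiv:2604.27877.

\bibitem[BNSZ]{BNSZ} M. Beck, T. T. Nguyen, B. Sandstede and K. Zumbrun, \emph{Nonlinear stability of source defects in oscillatory media}, arXiv:1802.07676.

\bibitem[CBA]{CBA} J.-M. Coron, G. Bastin and B. d'Andr\'ea-Novel, \emph{Dissipative boundary conditions for one-dimensional nonlinear hyperbolic systems}, SIAM J. Control Optim. 47 (2008).

\bibitem[Dr]{Dr} R. F. Dressler, \emph{Mathematical solution of the problem of roll-waves in inclined open channels}, Comm. Pure Appl. Math. 2 (1949).

\bibitem[DR]{DR} V. Duch\^ene and L. M. Rodrigues, \emph{Stability and instability in scalar balance laws: fronts and periodic waves}, arXiv:2006.14236.

\bibitem[EN]{EN} K.-J. Engel and R. Nagel, \emph{One-parameter semigroups for linear evolution equations}, Springer, 2000.

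\bibitem[FR]{FR} G. Faye and L. M. Rodrigues, \emph{Exponential asymptotic stability of Riemann shocks of hyperbolic systems of balance laws}, arXiv:2207.12686.

\bibitem[FJKT]{FJKT} C. Foias, M. S. Jolly, R. Kravchenko and E. S. Titi, \emph{A unified approach to determining forms for the 2D Navier--Stokes equations: the general interpolants case}, Russian Math. Surveys 69 (2014).

\bibitem[GSU]{GSU} Th. Gallay, G. Schneider and H. Uecker, \emph{Stable transport of information near essentially unstable localized structures}, Discrete Contin. Dyn. Syst. Ser. B 4 (2004).

\bibitem[GGK]{GGK} I. Gohberg, S. Goldberg and M. A. Kaashoek, \emph{Classes of linear operators, Vol. I}, Birkh\"auser, 1990.

\bibitem[JNRYZ]{JNRYZ} M. A. Johnson, P. Noble, L. M. Rodrigues, Z. Yang and K. Zumbrun, \emph{Spectral stability of inviscid roll waves}, Comm. Math. Phys. 367 (2019).

\bibitem[JNRZ]{JNRZ} M. A. Johnson, P. Noble, L. M. Rodrigues and K. Zumbrun, \emph{Behavior of periodic solutions of viscous conservation laws under localized and nonlocalized perturbations}, Invent. Math. 197 (2014).

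\bibitem[JZN]{JZN} M. A. Johnson, K. Zumbrun and P. Noble, \emph{Nonlinear stability of viscous roll waves}, SIAM J. Math. Anal. 43 (2011).

\bibitem[LY]{LY} T.-T. Li and W.-C. Yu, \emph{Boundary value problems for quasilinear hyperbolic systems}, Duke University Mathematics Series V, 1985.

\bibitem[LZ]{LZ} T.-P. Liu and Y. Zeng, \emph{Large time behavior of solutions for general quasilinear hyperbolic-parabolic systems of conservation laws}, Mem. Amer. Math. Soc. 125 (1997).

\bibitem[Me]{Me} G. M\'etivier, \emph{Stability of multidimensional shocks}, in Advances in the theory of shock waves, Birkh\"auser, 2001.

\bibitem[No]{No} P. Noble, \emph{Persistence of roll waves for the Saint Venant equations}, SIAM J. Math. Anal. 40 (2008/09).

\bibitem[Nu]{Nu} R. D. Nussbaum, \emph{The radius of the essential spectrum}, Duke Math. J. 37 (1970).

\bibitem[RM]{RM} J. Rauch and F. Massey, \emph{Differentiability of solutions to hyperbolic initial-boundary value problems}, Trans. Amer. Math. Soc. 189 (1974).

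\bibitem[RG]{RG} G. L. Richard and S. L. Gavrilyuk, \emph{A new model of roll waves: comparison with Brock's experiments}, J. Fluid Mech. 698 (2012).

\bibitem[RYZ]{RYZ} L. M. Rodrigues, Z. Yang and K. Zumbrun, \emph{Convective-wave solutions of the Richard-Gavrilyuk model for inclined shallow water flow}, arXiv:2209.11909.

\bibitem[RZ1]{RZ16} L. M. Rodrigues and K. Zumbrun, \emph{Periodic-coefficient damping estimates, and stability of large-amplitude roll waves in inclined thin film flow}, SIAM J. Math. Anal. 48 (2016).

\bibitem[RZ2]{RZ} L. M. Rodrigues and K. Zumbrun, \emph{Linear damping estimates for periodic roll wave solutions of the inviscid Saint-Venant equations and related systems of hyperbolic balance laws}, arXiv:2504.12804.

\bibitem[SS]{SS} B. Sandstede and A. Scheel, \emph{Defects in oscillatory media: toward a classification}, SIAM J. Appl. Dyn. Syst. 3 (2004).

\bibitem[Si]{Si} J. Simon, \emph{Compact sets in the space $L^p(0,T;B)$}, Ann. Mat. Pura Appl. 146 (1987).

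\bibitem[YZ]{YZ} Z. Yang and K. Zumbrun, \emph{Stability of hydraulic shock profiles}, Arch. Ration. Mech. Anal. 235 (2020).

\end{thebibliography}

\end{document}
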